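\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cExt}{\mathcal{E}xt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Disconnected moduli spaces of stable sheaves on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moduli spaces of Gieseker-semistable sheaves on $\PP^2$ are irreducible, and moduli spaces of rank one sheaves on $\PP^n$ are connected by Hartshorne's theorem on Hilbert schemes. We show that connectedness fails in higher rank for every $n\geq3$: there are two slope-stable vector bundles on $\PP^n$ with the same Chern character which lie in different connected components of the moduli space of semistable sheaves.
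\end{abstract}

\maketitle

\section{Introduction}

\subsection{Linear data and connectedness of moduli}

Much of what is known about moduli of sheaves on the projective plane comes from describing the sheaves by matrices. Barth \cite{Bar77} used monads to prove irreducibility for stable rank two bundles of even degree. Dr\'ezet and Le Potier \cite{DLP85} extended the method to semistable torsion-free sheaves of every rank, whose moduli spaces are all irreducible when nonempty. Maiorana \cite{Mai17} explained their construction through exceptional collections, as an identification with moduli spaces of quiver representations, and carried it over to $\PP^1\times\PP^1$. It is natural to ask how much of the resulting picture remains true for the Gieseker moduli spaces $\MM(v)$ of $\PP^n$ when $n\geq3$.

Irreducibility and good local behaviour are lost. The number of irreducible components is unbounded already for rank two bundles on $\PP^3$ \cite{Ein88}, and moduli spaces of sheaves can have arbitrarily bad singularities \cite{Vak06}. The open subset of locally free sheaves may be disconnected \cite{Har78}, but this says nothing about the projective scheme $\MM(v)$, in which the closures of its components are free to meet.

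Connectedness of $\MM(v)$ is the one global property that had a good chance to survive. In rank one it is Hartshorne's connectedness theorem for Hilbert schemes \cite{Har66}. Pardue \cite{Par96} extended that theorem to Quot schemes of sums of line bundles. Hence any two sheaves on $\PP^n$ with the same Hilbert polynomial are joined by a chain of flat families, and the question is whether such a chain can be found among semistable sheaves. On $\PP^3$ the answer is positive in rank two for small values of $c_2$ \cite{JMT17,AJT22,ABJR26}, and in rank at most four when the third Chern character is maximal \cite{Sch21}. The problem is recorded as open in \cite{GJ21} for rank two and in \cite{ABJR26} in general. Disconnected moduli spaces are known on other varieties, such as certain complete intersection surfaces \cite{CHK21} and blow-ups of the plane \cite{CH24}, but to our knowledge none was known on a projective space. The purpose of this paper is to construct them.

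Our tool is the kernel of an evaluation map $W\otimes\OO\to N(m)$, with $m$ large. The stability of such kernels was studied by Coand\u{a} \cite{Coa11} and by Ein, Lazarsfeld and Mustopa \cite{ELM13} for line bundles, by Rekuski \cite{Rek23} for sheaves of rank one, and by Mondal \cite{Mon26} for complete linear systems of Gieseker-stable sheaves on surfaces. We need a criterion in any rank which allows $W$ to be incomplete and $N$ to be Gieseker-unstable. As in \cite{Rek23}, we prove it by bounding the sections of a globally generated sheaf. The observation that, under a cohomological vanishing, all small deformations of a kernel bundle are again kernel bundles is due to Fantechi and Mir\'o-Roig \cite{FMR23}. Modifications of a fixed bundle in codimension three were used to describe moduli spaces in \cite{GJ21}.

\subsection{Outline of the paper}

Our main result is the following.

\begin{theorem}\label{main}
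For every $n\geq3$ there are classes $v\in K_0(\PP^n)$, of arbitrarily large rank, such that the moduli space $\MM(v)$ of Gieseker-semistable sheaves of class $v$ on $\PP^n_{\mathbb C}$ is disconnected. One can choose $v$ so as to have either of the following additional properties:
\begin{enumerate}
\item[(a)] $\MM(v)$ has a connected component consisting entirely of slope-stable vector bundles, and there is a slope-stable vector bundle of class $v$ outside this component;
\item[(b)] there are no strictly semistable sheaves of class $v$, and $\MM(v)$ carries a universal family.
\end{enumerate}
\end{theorem}

In \S\ref{prel} we fix notation and give the name \emph{block} to a projective family of stable sheaves which contains all the small deformations of its members. A block is a union of connected components of a moduli space, so our task is to find a block and a stable sheaf of the same class outside it. The stability criterion for kernels is proved in \S\ref{stab}.

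The general mechanism is described in \S\ref{mech}. We start from a block of vector bundles $K$, and consider the subspaces $W\subset H^0(K(l))$ whose codimension is slightly too small for $W$ to have a base locus of codimension two. The kernels of the maps $W\otimes\OO\to K(l)$, together with their modifications in codimension three, form a new block. Now suppose that there is a stable bundle $K'$ whose Hilbert polynomial is less than that of $K$ by a polynomial of degree $n-2$, and that this difference is too small to be the Hilbert polynomial of a quotient of $K$. Modifying the kernel bundle of $K'(l)$ in codimension two then gives a stable sheaf of the same class outside the new block (Theorem \ref{criterion}).

In \S\ref{appl} we construct such a pair $K,K'$. Both are duals of kernel bundles. The first comes from a block of stable sheaves, and the second from a Gieseker-unstable sheaf, whose kernel bundle becomes stable once we pass to a general subspace of sections.

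\section{Preliminaries}\label{prel}

\subsection{Moduli spaces of semistable sheaves}

We work over $\mathbb C$, on $\PP^n$ with $n\geq3$, and we refer to \cite{HL10} for stability and for the construction of the projective scheme $\MM(v)$. The letter $\Pi$ denotes a hyperplane, $\Lambda$ a linear subspace of codimension two, and $p$ a point. We regard the components $\ch_i$ of the Chern character as rational numbers.

A class $v\in K_0(\PP^n)$ is determined by its Hilbert polynomial $P_v(x)=\chi(v(x))$. We write $v\equiv w$ if $\ch_iv=\ch_iw$ for $i\leq3$, or equivalently if $P_v-P_w$ has degree at most $n-4$. For $n=3$ this means $v=w$. The relation is preserved by twists and by derived duals.

For a sheaf $N$ and a subspace $W\subset H^0(N)$ we put
\[
M_W:=\ker(W\otimes\OO\to N),
\]
and we write $M_N$ when $W=H^0(N)$. We will use the standard fact that a globally generated torsion-free sheaf of degree zero is trivial. It implies that a saturated subsheaf of degree zero in a trivial bundle $A\otimes\OO$ has the form $A_1\otimes\OO$ for a subspace $A_1\subset A$.

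\subsection{Blocks}

By a \emph{deformation} of a sheaf $E$ we mean a flat family $\widetilde E$ of sheaves on $\PP^n$ over a smooth pointed curve $(T,0)$, with $\widetilde E_0\simeq E$. We allow ourselves to shrink $T$ around $0$. In particular we assume that $T$ is affine and that $0$ is cut out by a function $s$.

\begin{definition}
A nonempty set $\mathcal Y$ of isomorphism classes of Gieseker-stable sheaves of the same class $v$ is a \emph{block} if it satisfies the following conditions:
\begin{itemize}
\item[(B1)] there is a flat family over a projective scheme whose fibres at closed points are exactly the members of $\mathcal Y$;
\item[(B2)] if $\widetilde E$ is a deformation of a member of $\mathcal Y$, then $\widetilde E_\tau\in\mathcal Y$ for all $\tau$ near $0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{component}
A block of class $v$ is the set of closed points of a union of connected components of $\MM(v)$.
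\end{lemma}

\begin{proof}
By (B1), the members of the block $\mathcal Y$ form a closed subset $Y\subset\MM(v)$. Write $\MM(v)$ as a good quotient $\pi\colon R\to\MM(v)$ of an open subscheme of a Quot scheme. Since the members of $\mathcal Y$ are stable, $\pi^{-1}(Y)$ is the locus where the universal quotient belongs to $\mathcal Y$. If it were not open, there would be a map from a smooth pointed curve to $R$ sending $0$ into $\pi^{-1}(Y)$ and every other point outside it, contradicting (B2). Good quotients are submersive, so $Y$ is open.
\end{proof}

Local freeness is an open condition in flat families. Therefore the duals of the members of a block of slope-stable vector bundles form a block too. Our way of checking (B2) is the following lemma, a variant of \cite[Thm.~1.2]{FMR23}.

\begin{lemma}\label{lift}
Let $0\to E\to W\otimes\OO\to G\to0$ be exact, with $\Ext^2(G,\OO)=0$, and let $\widetilde E$ be a deformation of $E$. After shrinking $T$, the sequence extends to an exact sequence
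\[
0\to\widetilde E\to W\otimes\OO_{\PP^n\times T}\to\widetilde G\to0,
\]
where $\widetilde G$ is a deformation of $G$.
\end{lemma}

\begin{proof}
Since $H^1(\OO)=0$, we have $\Ext^1(E,\OO)=0$. By flatness there is an exact sequence
\[
\Hom(\widetilde E,\OO)\to\Hom(E,\OO)\to\Ext^1(\widetilde E,\OO)\xrightarrow{\,s\,}\Ext^1(\widetilde E,\OO)\to\Ext^1(E,\OO)=0 .
\]
By Nakayama's lemma the finite $\OO(T)$-module $\Ext^1(\widetilde E,\OO)$ vanishes near $0$, so the inclusion $E\to W\otimes\OO$ extends to $\widetilde E$. The extension is injective on the central fibre. By the local criterion for flatness, it is injective with flat cokernel over a neighbourhood of $0$.
\end{proof}

\subsection{Generic splitting types}

A general line $\ell$ avoids the singularities of a torsion-free sheaf $Q$. The \emph{type} of $Q$ is the list of integers $q_i$ such that $Q|_\ell\simeq\bigoplus_i\OO_\ell(q_i)$. Their sum is $\deg Q$, and they are nonnegative if $Q$ is globally generated. We recall two standard facts, the second of which is the Grauert--M\"ulich argument \cite[Ch.~2, \S2.1]{OSS80}.

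\begin{lemma}\label{type}
Let $Q$ be a torsion-free sheaf of type $(q_i)$.
\begin{enumerate}
\item $h^0(Q)\leq\sum_{q_i\geq0}\binom{q_i+n}{n}$.
\item If the integer $u$ is not one of the $q_i$, then $Q$ has a saturated subsheaf $Q_{>u}$ whose restriction to a general line is the sum of the summands of degree greater than $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The restriction of $Q$ to a general hyperplane is torsion-free of the same type, and $h^0(Q)\leq\sum_{j\geq0}h^0(Q|_\Pi(-j))$. Use induction on the dimension, starting from a line.

(2) Consider the open set of lines which avoid the singularities of $Q$ and on which $Q$ has the generic type. Let $\mathbb F$ be the universal line over it, with projection $\pi\colon\mathbb F\to\PP^n$. The summands of degree greater than $u$ form a subbundle $F\subset\pi^*Q$. On each line, the relative tangent bundle of $\pi$ restricts to $\OO_\ell(-1)^{n-1}$, while all the summands of $\mathcal Hom(F,\pi^*Q/F)$ have degree at most $-2$. So the derivative of $F$ along the fibres of $\pi$ vanishes. These fibres are connected, hence $F$ descends to a subbundle of $Q$ on the open set $\pi(\mathbb F)$. Take its saturated extension to $\PP^n$.
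\end{proof}

\section{Stability of kernel sheaves}\label{stab}

\subsection{A stability criterion}

The next proposition reduces the slope stability of $M_W$ to a count of sections. The sheaf $N$ is only required to be slope-semistable.

\begin{proposition}\label{kernel}
Let $\mathcal B$ be a bounded set of slope-semistable torsion-free sheaves with the same Hilbert polynomial, of rank $r$ and slope $\mu$, and let $\gamma>0$. For all sufficiently large $m$ the following holds. Let $N\in\mathcal B$, and let $W\subset H^0(N(m))$ be a subspace of codimension at most $\gamma m^{n-2}$ which generates $N(m)$ outside a subset of codimension at least two. Suppose that
\begin{equation}\label{linstab}
\frac{\dim\bigl(W\cap H^0(N_1(m))\bigr)}{\rk N_1}<\frac{\dim W}{r}
\end{equation}
for every saturated subsheaf $N_1\subset N$ of slope $\mu$ with $0<\rk N_1<r$. Then $M_W$ is slope-stable.
\end{proposition}

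\begin{proof}
All the constants below depend only on $\mathcal B$ and $\gamma$. Fix an integer $\beta$ which bounds from above the types of the members of $\mathcal B$, and put
\[
\phi(x):=\frac1x\left(\binom{x+n}{n}-1\right).
\]
This is a polynomial of degree $n-1$ with positive coefficients and leading coefficient $1/n!$. By Lemma \ref{type}(1), a torsion-free sheaf $Q$ of nonnegative type $(q_i)$ satisfies
\begin{equation}\label{sections}
h^0(Q)-\rk Q\leq\sum_iq_i\,\phi(q_i).
\end{equation}
The slope of $M_W$ is $-1/\lambda$, where
\[
\lambda:=\frac{\dim W-r}{r(m+\mu)} .
\]
Riemann--Roch gives $\dim W=r\binom{m+\mu+n}{n}+O(m^{n-2})$, so $\lambda=\phi(m+\mu)+O(m^{n-3})$. Hence, for $j$ in any fixed bounded range,
\begin{equation}\label{expansion}
\phi(m+j)-\lambda=\kappa\,(j-\mu)\,m^{n-2}+O(m^{n-3}),\qquad\kappa:=\frac{n-1}{n!}.
\end{equation}

Suppose that $E\subset M_W$ is saturated, with $0<\rk E<\rk M_W$ and slope at least $-1/\lambda$. The sheaf $Q:=(W\otimes\OO)/E$ is torsion-free and globally generated, and the evaluation map factors through $Q\to N(m)$. Its degree $\delta$ satisfies
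\begin{equation}\label{destab}
\lambda\delta\leq\rk E,\qquad\text{and therefore}\qquad\delta<r(m+\mu).
\end{equation}
So fewer than $3r$ entries of the type of $Q$ exceed $m/2$, and we can choose integers
\[
u_1\in[m+\beta,\,m+\beta+3r],\qquad u_2\in(m/2,\,m/2+3r]
\]
which do not occur in it. The subsheaf $Q_{>u_1}$ maps to zero in $N(m)$, because it does so on a general line. Put $\bar Q:=Q/Q_{>u_1}$, $Q_1:=\bar Q_{>u_2}$ and $Q_2:=\bar Q/Q_1$. These sheaves are torsion-free, and $\deg Q_1+\deg Q_2\leq\delta$. The inclusion $W\subset H^0(N(m))$ factors through $H^0(\bar Q)$. Setting $W_1:=W\cap H^0(Q_1)$, we get
\begin{equation}\label{split}
\rk E=\dim W-\rk Q\leq(\dim W_1-\rk Q_1)+(h^0(Q_2)-\rk Q_2).
\end{equation}
As $\phi(u_2)/\lambda$ tends to $2^{1-n}$, inequality \eqref{sections} bounds the last term by $\frac12\lambda\deg Q_2$. If $Q_1=0$, we obtain $0<\rk E\leq\frac12\lambda\delta$, contradicting \eqref{destab}. If $Q_1\neq0$, we reach the same contradiction by proving that
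\begin{equation}\label{claim}
\dim W_1-\rk Q_1-\lambda\deg Q_1<0 .
\end{equation}

Let $(q_1,\dots,q_k)$ be the type of $Q_1$. Thus $1\leq k<3r$ and $m/2<q_i<m+\beta+3r$. By \eqref{sections}, the left side of \eqref{claim} is at most
\[
\Sigma:=\sum_{i=1}^kq_i\bigl(\phi(q_i)-\lambda\bigr).
\]
By \eqref{expansion} each summand is at most $C_0m^{n-1}$, for a constant $C_0>0$. Fix a constant $C$ with $\kappa(C+\mu)>6rC_0$. If some $q_i$ is at most $m-C$, the corresponding summand is at most
\[
\frac m2\bigl(\phi(m-C)-\lambda\bigr)=-\frac\kappa2(C+\mu)m^{n-1}+O(m^{n-2}),
\]
and $\Sigma<0$. So we may assume that $q_i=m+O(1)$ for all $i$. Three cases remain.
\begin{enumerate}
\item The map $Q_1\to N(m)$ is not injective. Its image has rank at most $k-1$ and type bounded by $m+\beta$, so $\dim W_1\leq(k-1)\binom{m+\beta+n}{n}$. Since $\lambda\deg Q_1=km^n/n!+O(m^{n-1})$, inequality \eqref{claim} holds.
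\item The map is injective, and $Q_1$ has slope $m+\nu$ with $\nu<\mu$. Then $k(\nu-\mu)\leq-1/r$, and \eqref{expansion} gives $\Sigma=\kappa k(\nu-\mu)m^{n-1}+O(m^{n-2})<0$.
\item The map is injective, and $Q_1$ has slope $m+\mu$. Then $k<r$ by \eqref{destab}. The saturation of $Q_1$ is a subsheaf $N_1(m)$ to which \eqref{linstab} applies, and
\[
\dim W_1-k<k\,\frac{\dim W-r}{r}=\lambda\deg Q_1 .
\]
\end{enumerate}
Since $N$ is slope-semistable, there are no other cases.
\end{proof}

\subsection{Complete linear systems}

\begin{proposition}\label{complete}
Let $\mathcal Y$ be a bounded set of Gieseker-stable torsion-free sheaves of the same class. For all sufficiently large $m$:
\begin{enumerate}
\item the sheaves $M_{N(m)}$, for $N\in\mathcal Y$, are slope-stable, and $M_{N(m)}$ determines $N$ up to isomorphism;
\item if $\mathcal Y$ is a block, then so is $\{M_{N(m)}\mid N\in\mathcal Y\}$.
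\end{enumerate}
\end{proposition}

\begin{proof}
Take $m$ so large that every $N(m-n-1)$ is $0$-regular, and write $W=H^0(N(m))$. By Serre duality,
\begin{equation}\label{vanish}
\Ext^i(N(m),\OO)=0\quad\text{for } i\leq2 .
\end{equation}
Here we use $n\geq3$.

(1) By Grothendieck's lemma \cite[Lemma 1.7.9]{HL10}, the saturated subsheaves of the members of $\mathcal Y$ that have the same slope as these members form a bounded set. For large $m$, condition \eqref{linstab} thus follows from Gieseker stability, and Proposition \ref{kernel} applies. By \eqref{vanish} we have $\Hom(M_{N(m)},\OO)=W^\vee$, so $N(m)$ is the cokernel of the canonical map $M_{N(m)}\to\Hom(M_{N(m)},\OO)^\vee\otimes\OO$.

(2) For (B1), take the kernel of the relative evaluation map of a projective family parametrizing $\mathcal Y$. For (B2), apply Lemma \ref{lift} to a deformation $\widetilde E$ of $M_{N(m)}$. The cokernel $\widetilde G$ is a deformation of $N(m)$, so $\widetilde G_\tau(-m)\in\mathcal Y$ for $\tau$ near $0$. The spaces $H^0(\widetilde G_\tau)$ form a vector bundle on $T$. The map $W\to H^0(\widetilde G_\tau)$ is an isomorphism for $\tau=0$, hence for $\tau$ near $0$, and there $\widetilde E_\tau\simeq M_{\widetilde G_\tau}$.
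\end{proof}

\section{Incomplete linear systems and connected components}\label{mech}

Throughout this section $\mathcal K$ is a block of slope-stable vector bundles of class $w$, and $\rho$ is an integer such that $K(\rho)$ is globally generated for all $K\in\mathcal K$. We take a sufficiently large integer $l$, an integer $k\geq0$, and an integer $c$ with
\begin{equation}\label{range}
0\leq c<h^0\bigl(\OO_\Lambda(l-\rho-3)\bigr)=\binom{l-\rho+n-5}{n-2}.
\end{equation}
How large $l$ has to be will not depend on $c$ or $k$. Set
\begin{equation}\label{class}
b:=P_w(l)-c,\qquad v:=b[\OO]-w(l)-k[\OO_p].
\end{equation}

\begin{definition}
We denote by $\mathcal Z$ the set of sheaves of class $v$ which are isomorphic to a subsheaf of $M_W$, for some $K\in\mathcal K$ and some $b$-dimensional subspace $W\subset H^0(K(l))$.
\end{definition}

We are going to prove that $\mathcal Z$ is a block.

\subsection{Base loci}

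Inequality \eqref{range} is used through the following lemma. Its proof is a growth estimate of Macaulay type, obtained by restricting to hyperplanes as in \cite{Gre89}.

\begin{lemma}\label{base}
Let $K\in\mathcal K$, and let $W\subset H^0(K(l))$ have codimension $c$. Let $I$ and $C$ be the image and the cokernel of $W\otimes\OO\to K(l)$. Then $\dim C\leq n-3$ and $\Ext^2(I,\OO)=0$.
\end{lemma}

\begin{proof}
Put $d:=l-\rho$. Choose a general flag of linear subspaces $\PP^n=L_n\supset\dots\supset L_3\supset L_2$, and write $C_i$ and $I_i$ for the restrictions of $C$ and $I$ to $L_i$. The equation $y_i$ of $L_{i-1}$ in $L_i$ is a non-zero-divisor on $C_i$. Thus we have exact sequences
\[
0\to I_i\to K(l)|_{L_i}\to C_i\to0,\qquad 0\to I_i(-1)\to I_i\to I_{i-1}\to0 .
\]
Let $V^i_j\subset H^0(C_i(j-d))$ be the image of $H^0(K(\rho))\otimes H^0(\OO(j))$, and let $f_i(j)$ be its dimension, so that $f_i(-1)=0$. Multiplication by $y_i$ embeds $V^i_{j-1}$ in the kernel of the surjection $V^i_j\to V^{i-1}_j$. Hence
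\[
f_i(j)\geq f_i(j-1)+f_{i-1}(j)\qquad(3\leq i\leq n).
\]
Moreover $f_n(d)\leq c$, since $W$ maps to zero in $H^0(C)$.

Suppose that $f_3(j)>f_3(j-1)$ for all $0\leq j\leq d-3$. For these $j$ we have $f_3(j)\geq j+1$, and by induction $f_i(j)\geq\binom{j+i-2}{i-2}$. This gives $c\geq f_n(d)\geq f_n(d-3)\geq\binom{d+n-5}{n-2}$, contrary to \eqref{range}.

So $V^3_{j_0}=y_3V^3_{j_0-1}$ for some $0\leq j_0\leq d-3$. The graded module $\bigoplus_jV^3_j$ is generated in degree $0$, so the same equality holds in all higher degrees, and $f_3(j)$ is constant for $j\geq d-4$. On the other hand $V_j^3=H^0(C_3(j-d))$ for $j\gg0$, because $K(\rho)$ is globally generated. It follows that $C_3$ has finite length, whence $\dim C\leq n-3$. It also follows that
\[
H^0\bigl(K(l+j)|_{L_3}\bigr)\to H^0(C_3(j))
\]
is surjective for $j\geq-4$. Since $l$ is large, $H^1(K(l+j)|_{L_3})=0$ for these $j$, and so $H^1(I_3(j))=0$ for $j\geq-4$.

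We now show by induction on $i\geq3$ that $H^{i-2}(I_i(j))=0$ for $j\geq-i-1$. By the statement for $i-1$, the map $H^{i-2}(I_i(j))\to H^{i-2}(I_i(j+1))$ is injective for all such $j$, and Serre vanishing completes the step. For $i=n$ we obtain $\Ext^2(I,\OO)\simeq H^{n-2}(I(-n-1))^\vee=0$.
\end{proof}

Now let $S\subset M_W$ be a member of $\mathcal Z$, and put $G:=(W\otimes\OO)/S$ and $J:=M_W/S$. There are exact sequences
\begin{equation}\label{two}
0\to J\to G\to I\to0,\qquad0\to I\to K(l)\to C\to0 .
\end{equation}
From \eqref{class} we get $[J]=[C]+k[\OO_p]$. Therefore both $J$ and $C$ have dimension at most $n-3$.

\subsection{Condition (B1)}

\begin{lemma}\label{closed}
The set $\mathcal Z$ is nonempty and satisfies \textup{(B1)}. Its members are slope-stable, and each is locally free outside a subset of codimension at least three.
\end{lemma}

\begin{proof}
The sheaf $M_W$ is slope-stable by Lemma \ref{base} and Proposition \ref{kernel}, in which condition \eqref{linstab} is empty because $K$ is slope-stable. Outside the supports of $J$ and $C$, the sheaf $S$ equals $M_W$ and is the kernel of a surjection of vector bundles. This proves the last assertion. A general $W$ generates $K(l)$, and then any subsheaf of colength $k$ in $M_W$ belongs to $\mathcal Z$.

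Let $\widetilde K$ be a family as in (B1) for $\mathcal K$. Over its base, form the Grassmann bundle of $b$-dimensional subspaces $W\subset H^0(K(l))$. Over this, form the relative Quot scheme of quotients of $W\otimes\OO$ of class $w(l)+k[\OO_p]$. Since $\widetilde K$ is flat, the locus where the universal subsheaf maps to zero in $\widetilde K(l)$ is closed, hence projective. The universal subsheaf is a flat family on this locus, and its fibres are exactly the members of $\mathcal Z$.
\end{proof}

\subsection{Condition (B2)}

\begin{lemma}\label{open}
The set $\mathcal Z$ satisfies \textup{(B2)}.
\end{lemma}

\begin{proof}
Let $\widetilde S$ be a deformation of $S\in\mathcal Z$, and keep the notation of \eqref{two}. For $i\leq2$ we have $\cExt^i(J,\OO)=\cExt^i(C,\OO)=0$, and hence also $\Ext^i(J,\OO)=0$. Together with Lemma \ref{base}, this gives
\[
\Ext^2(G,\OO)=0,\qquad\cExt^1(G,\OO)=0,\qquad G^\vee=K(l)^\vee .
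\]
By Lemma \ref{lift}, $\widetilde S$ is the kernel of a surjection $W\otimes\OO\to\widetilde G$, where $\widetilde G$ is a deformation of $G$. On $\PP^n\times T$ there is an exact sequence
\[
0\to\widetilde G^\vee\xrightarrow{\,s\,}\widetilde G^\vee\to G^\vee\to\cExt^1(\widetilde G,\OO)\xrightarrow{\,s\,}\cExt^1(\widetilde G,\OO)\to\cExt^1(G,\OO)=0 .
\]
By Nakayama's lemma, $\cExt^1(\widetilde G,\OO)$ vanishes along the central fibre. So $\widetilde G^\vee$ is a deformation of the vector bundle $K(l)^\vee$, and after shrinking $T$ it is locally free. Consequently $\widetilde G^{\vee\vee}=\widetilde K(l)$ for a deformation $\widetilde K$ of $K$. The natural map $\widetilde G\to\widetilde K(l)$ restricts on the central fibre to the map $G\to K(l)$ of \eqref{two}.

Since $\mathcal K$ is a block, $\widetilde K_\tau\in\mathcal K$ for $\tau$ near $0$. The induced map $W\to H^0(\widetilde K_\tau(l))$ is injective for $\tau=0$, hence for $\tau$ near $0$. Finally, $\widetilde S_\tau$ lies in the kernel of $W\otimes\OO\to\widetilde K_\tau(l)$. Thus $\widetilde S_\tau\in\mathcal Z$.
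\end{proof}

\subsection{Conclusions}

We have shown that $\mathcal Z$ is a block. We now give a condition under which it is not the whole moduli space.

\begin{theorem}\label{criterion}
Let $\mathcal K$ be a block of slope-stable vector bundles of class $w$, such that $K(\rho)$ is globally generated for all $K\in\mathcal K$. Suppose that there is a slope-stable vector bundle $K'$ with
\begin{equation}\label{gap}
w-[K']\equiv[\OO_\Lambda(-\rho-4)].
\end{equation}
For $l\gg0$ and any $k\geq0$, put
\[
v=P_{K'}(l)\,[\OO]-w(l)-k[\OO_p].
\]
Then there are a block $\mathcal Z$ of slope-stable sheaves of class $v$ and a slope-stable sheaf $S'\notin\mathcal Z$ of class $v$. In particular, $\MM(v)$ is disconnected.
\end{theorem}

\begin{proof}
Let $R:=P_w-P_{K'}$ and $c:=R(l)$. By \eqref{gap}, the polynomial
\[
\binom{x-\rho+n-5}{n-2}-R(x)
\]
has leading term $x^{n-3}/(n-3)!$, while $R$ has leading term $x^{n-2}/(n-2)!$. So $c$ satisfies \eqref{range} for large $l$, and $v$ is the class \eqref{class}. Let $\mathcal Z$ be the block given by Lemmas \ref{closed} and \ref{open}.

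The vector bundle $M':=M_{K'(l)}$ is slope-stable by Proposition \ref{complete}, and $[M']-v$ has Hilbert polynomial $R(x+l)+k$. Writing $\nabla f(x)=f(x)-f(x-1)$, we have
\[
R(x+l)=\sum_{i=0}^{n-2}c_i\binom{x+i}{i},\qquad c_i=(\nabla^iR)(l-1).
\]
For large $l$ the $c_i$ are positive integers, and their sum is $c$. Hence $R(x+l)$ is the Hilbert polynomial of the quotient
\[
F:=\bigoplus_{i=0}^{n-2}\OO_{\PP^i}^{\oplus c_i}
\]
of $\OO^{\oplus c}$, where $\PP^i\subset\PP^n$ is a linear subspace.

The bundle $M'^\vee$ is globally generated. Its rank grows like $l^n$, so it is at least $c+n$. Therefore $c$ general sections of $M'^\vee$ are linearly independent at every point, and they define a surjection $M'\to\OO^{\oplus c}\to F$. Let $S'$ be a subsheaf of colength $k$ in its kernel. Then $S'$ has class $v$, and it is slope-stable because it agrees with $M'$ in codimension one. Its double dual is $M'$, and $M'/S'$ has dimension $n-2$. So $S'$ fails to be locally free along a subset of codimension two, and $S'\notin\mathcal Z$ by Lemma \ref{closed}. The last assertion follows from Lemma \ref{component}.
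\end{proof}

\section{Application to $\PP^n$}\label{appl}

It remains to construct $\mathcal K$ and $K'$. Fix an integer $t\geq4$ so large that
\begin{equation}\label{choice}
a:=\binom{t+n-1}{n-1}>4(t+3)\binom{t+n-3}{n-3}.
\end{equation}
This is possible because the quotient of the two binomial coefficients is quadratic in $t$. Since $\binom{t+n-3}{n-3}\geq n-2$, we also have
\begin{equation}\label{choice2}
3a>n(t+3).
\end{equation}

\subsection{The first bundle}

For a hyperplane $\Pi$, let $A:=H^0(\OO_\Pi(t))$, a space of dimension $a$, and define $B=B_\Pi$ by the evaluation sequence
\[
0\to B\to A\otimes\OO\to\OO_\Pi(t)\to0 .
\]
This is a vector bundle of rank $a$ and degree $-1$. The sequence shows that
\begin{equation}\label{cohB}
H^0(B)=0,\quad H^1(B(j))=0\ \ (j\geq0),\quad H^i(B(j))=0\ \ (2\leq i\leq n-1,\ j\in\mathbb Z).
\end{equation}

\begin{definition}
Let $\mathcal N$ be the set of torsion-free sheaves $N$ which fit into an exact sequence
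\begin{equation}\label{ext}
0\to B_\Pi\to N\to\OO_{\Pi'}(-3)\to0
\end{equation}
for some hyperplanes $\Pi$ and $\Pi'$, possibly equal.
\end{definition}

A nonzero subsheaf of $\OO_\Pi(j)$ whose divisorial zero locus has degree $\delta$ has degree $1$ and $\ch_2=j-\delta-\frac12$. In particular, the members of $\mathcal N$ have rank $a$, degree $0$ and $\ch_2=-(t+3)$.

\begin{lemma}\label{Nstable}
The bundles $B_\Pi$ are slope-stable, and the members of $\mathcal N$ are Gieseker-stable.
\end{lemma}

\begin{proof}
Let $G\subset B$ be a saturated subsheaf of rank $k>0$, and let $\bar G$ be its saturation in $A\otimes\OO$. Then $G=B\cap\bar G$ and $\bar G/G\subset\OO_\Pi(t)$. If $\deg\bar G=0$, then $\bar G=A_1\otimes\OO$ for a subspace $A_1\subset A$, and $\deg G=-1$. Otherwise $\deg G\leq\deg\bar G\leq-1$. Thus every nonzero subsheaf of $B$ has degree at most $-1$. It follows that $B$, and every subsheaf of $B$ of degree $-1$, is slope-stable.

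Now let $E\subset N$ be saturated of rank $0<k<a$, and put $G:=E\cap B$. Since $E/G\subset\OO_{\Pi'}(-3)$, we have $\deg E\leq0$. Suppose that $\deg E=0$. Then $\deg G=-1$ and $E/G\neq0$, so
\[
\ch_2E\leq\ch_2G-\tfrac72 .
\]
It suffices to prove that $\ch_2E/k<-(t+3)/a$. There are two cases.
\begin{enumerate}
\item $\bar G=A_1\otimes\OO$. Let $\delta$ be the degree of the fixed divisor of the linear system $A_1$ on $\Pi$. Then $\ch_2G=-(t-\delta-\frac12)$, so $\ch_2E\leq-(t+3-\delta)$, and we need $k/a<1-\delta/(t+3)$. This is clear if $\delta=0$. If $\delta>0$, it follows from
\[
\frac ka\leq\frac1a\binom{t-\delta+n-1}{n-1}=\prod_{i=1}^{n-1}\frac{t+i-\delta}{t+i}\leq1-\frac{\delta}{t+1}.
\]
\item $\deg\bar G=-1$. Then $\bar G/G$ has degree zero, so $G=\bar G$. The torsion-free sheaf $Q=(A\otimes\OO)/G$ is globally generated of degree one, hence of type $(1,0,\dots,0)$. As $H^0(G)=0$, Lemma \ref{type}(1) gives $a\leq h^0(Q)\leq\rk Q+n$, that is, $k\leq n$. The Bogomolov inequality for the slope-stable sheaf $G$ gives $\ch_2G\leq1/(2k)\leq\frac12$. Hence $\ch_2E/k\leq-3/n$, and we conclude by \eqref{choice2}.\qedhere
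\end{enumerate}
\end{proof}

\begin{proposition}\label{Nblock}
The set $\mathcal N$ is a block.
\end{proposition}

\begin{proof}
We first check (B1). Let $y$ be an equation of $\Pi'$. For $N$ as in \eqref{ext}, multiplication by $y$ embeds $N$ in $B(1)$. The image is the inverse image of a subsheaf $\OO_{\Pi'}(-3)\subset B(1)|_{\Pi'}$, which is given by a nonzero section of $B(4)|_{\Pi'}$. Conversely, each nonzero section defines a member of $\mathcal N$ in this way. By \eqref{cohB},
\[
h^0(B(4)|_{\Pi'})=h^0(B(4))-h^0(B(3)).
\]
This number is positive and independent of $(\Pi,\Pi')$. So these spaces of sections form a vector bundle over the variety of pairs of hyperplanes. On its projective bundle, the inverse image construction gives the required flat family.

For (B2) we make three observations.
\begin{enumerate}
\item A small deformation of $\OO_\Pi(j)$ is again of this form. Indeed, since $H^1(\OO_\Pi)=0$, the surjection $\OO(j)\to\OO_\Pi(j)$ extends to the deformation, and a subscheme with the Hilbert polynomial of a hyperplane is a hyperplane.
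\item A small deformation of $B_\Pi$ is again of this form. We have
\[
\Ext^2(\OO_\Pi(t),\OO)\simeq H^{n-2}(\OO_\Pi(t-n-1))^\vee=0,
\]
so Lemma \ref{lift} applies. By (1), the nearby cokernels are sheaves $\OO_{\Pi_\tau}(t)$, and $A\to H^0(\OO_{\Pi_\tau}(t))$ is an isomorphism for $\tau$ near $0$.
\item $\Ext^1(B,\OO_{\Pi'}(-3))=0$. This group lies in an exact sequence between
\[
\Ext^1(B,\OO(-3))\simeq H^{n-1}(B(2-n))^\vee\quad\text{and}\quad\Ext^2(B,\OO(-4))\simeq H^{n-2}(B(3-n))^\vee,
\]
and both vanish by \eqref{cohB}.
\end{enumerate}
Let $\widetilde N$ be a deformation of $N\in\mathcal N$. By (3) and \cite[Prop.~2.2.7]{HL10}, the relative Quot scheme of $\widetilde N$ is smooth over $T$ at the quotient $N\to\OO_{\Pi'}(-3)$. So \eqref{ext} extends to an exact sequence of flat families over an \'etale neighbourhood of $0$. By (1), (2) and the openness of torsion-freeness, $\widetilde N_\tau\in\mathcal N$ for $\tau$ near $0$.
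\end{proof}

\begin{proposition}\label{first}
For $m\gg0$, the set $\mathcal K:=\{M_{N(m)}^\vee\mid N\in\mathcal N\}$ is a block of slope-stable vector bundles, and $K(m-4)$ is globally generated for all $K\in\mathcal K$.
\end{proposition}

\begin{proof}
Since $H^1(B(3))=0$, the surjection $\OO(-3)\to\OO_{\Pi'}(-3)$ lifts to $N$. This gives a locally free resolution
\[
0\to\OO(-4)\to\OO(-3)\oplus B\to N\to0 .
\]
Lift $W=H^0(N(m))$ to a space of sections of $\OO(m-3)\oplus B(m)$. We obtain an exact sequence
\[
0\to M_{N(m)}\to(W\otimes\OO)\oplus\OO(m-4)\to\OO(m-3)\oplus B(m)\to0 .
\]
Thus $M_{N(m)}$ is locally free, and its dual is a quotient of $(W^\vee\otimes\OO)\oplus\OO(4-m)$. The remaining assertions follow from Propositions \ref{complete} and \ref{Nblock} by dualizing.
\end{proof}

\subsection{The second bundle}

Take coordinates $x_0,\dots,x_n$. In the hyperplane $\Pi=\{x_0=0\}$ consider the subschemes
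\[
Z:=\{x_1=x_2^4=0\}\ \subset\ D:=\{x_1x_3^{t+1}+x_2^{t+2}=0\}.
\]
The hypersurface $D\subset\Pi$ is integral, because its equation is linear in $x_1$ with coprime coefficients. Let $F:=\mathcal I_{Z/D}(t)$. Write
\[
A=H^0(\OO_\Pi(t))=A_0\oplus(x_1,x_2^4)_t
\]
for some complement $A_0$. Then $\dim A_0\leq4\binom{t+n-3}{n-3}$, so by \eqref{choice}
\begin{equation}\label{A0}
(t+3)\dim A_0<a .
\end{equation}
The second summand injects into $H^0(F)$, since $\deg D>t$, and generates $F$, since $t\geq4$. Projecting onto this summand, we obtain a surjection $A\otimes\OO\to F$. Define $N'$ by
\[
0\to N'\to A\otimes\OO\to F\to0 .
\]
This is a slope-semistable sheaf of rank $a$ and degree $0$. It is not Gieseker-semistable, as it contains $A_0\otimes\OO$. The sheaves $\OO_D$ and $\OO_Z$ have projective dimension $2$ and $3$, so $F$ has projective dimension at most $2$, and $N'$ at most $1$.

We have $[F]=[\OO_\Pi(t)]-[\OO_\Pi(-2)]-[\OO_Z(t)]$. For $N\in\mathcal N$ it follows that
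\begin{equation}\label{diff}
[N']-[N]=[\OO_\Lambda(-2)]+[\OO_Z(t)]\equiv[\OO_\Lambda(2)],
\end{equation}
where the last step uses that $Z$ has codimension three and degree four.

\begin{proposition}\label{second}
For $m\gg0$, let $W\subset H^0(N'(m))$ be a general subspace of dimension $P_N(m)$. Then $K':=M_W^\vee$ is a slope-stable vector bundle, and for $K\in\mathcal K$ we have
\[
[K]-[K']\equiv[\OO_\Lambda(-m)].
\]
\end{proposition}

\begin{proof}
Put $\eta:=m^{n-2}/(n-2)!$. By \eqref{ext} and \eqref{diff},
\begin{equation}\label{dimW}
\dim W=a\binom{m+n}{n}-(t+3)\eta+O(m^{n-3}),\qquad c_0:=\codim W=\eta+O(m^{n-3}).
\end{equation}
A general $W$ generates $N'(m)$. Since $N'$ has projective dimension at most one, $M_W$ is then locally free. Moreover,
\[
[M_{N(m)}]-[M_W]=[N'(m)]-[N(m)]\equiv[\OO_\Lambda(m+2)].
\]
The derived dual of $\OO_\Lambda(j)$ is $\OO_\Lambda(2-j)[-2]$, so dualizing gives the stated congruence. It remains to verify \eqref{linstab}.

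For $0\neq\alpha\in A$, the space $U_\alpha:=\alpha\otimes x_0H^0(\OO(m-1))$ is contained in $H^0(N'(m))$, because $x_0$ annihilates $F$. The subspaces $W$ with $W+U_\alpha\neq H^0(N'(m))$ form a Schubert variety of codimension
\[
\binom{m+n-1}{n}-c_0+1
\]
in the Grassmannian. For large $m$ this exceeds $\dim\PP(A)=a-1$. Hence a general $W$ satisfies
\begin{equation}\label{transverse}
W+U_\alpha=H^0(N'(m))\quad\text{for all }\alpha\neq0 .
\end{equation}

A saturated subsheaf of $N'$ of slope $0$ and rank $0<k<a$ has the form $N_1=N'\cap(A_1\otimes\OO)$, where $A_1\subset A$ has dimension $k$. The space $H^0(N_1(m))$ contains $U_\alpha$ for any nonzero $\alpha\in A_1$. So \eqref{transverse} gives
\[
\dim\bigl(W\cap H^0(N_1(m))\bigr)=h^0(N_1(m))-c_0 .
\]
If $A_1\subset A_0$, then $h^0(N_1(m))=k\binom{m+n}{n}$. Otherwise $A_1$ contains an element with nonzero image in $H^0(F)$. As $D$ is integral, the map $A_1\otimes H^0(\OO(m))\to H^0(F(m))$ then has rank at least $h^0(\OO_D(m))=(t+2)\eta+O(m^{n-3})$. Thus, uniformly in $A_1$,
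\[
\dim\bigl(W\cap H^0(N_1(m))\bigr)\leq k\binom{m+n}{n}-\varepsilon\eta+O(m^{n-3}),\qquad
\varepsilon=\begin{cases}1&\text{if }A_1\subset A_0,\\ t+3&\text{otherwise.}\end{cases}
\]
In view of \eqref{dimW}, condition \eqref{linstab} holds for large $m$ provided that $\varepsilon/k>(t+3)/a$. In the first case this follows from \eqref{A0}, and in the second from $k<a$. By Proposition \ref{kernel}, $M_W$ is slope-stable, and so is its dual.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $m$ large enough for Propositions \ref{first} and \ref{second}, and put $\rho=m-4$. Then $-m=-\rho-4$, so $\mathcal K$ and $K'$ satisfy the hypotheses of Theorem \ref{criterion}. For $l\gg0$ and $k\geq0$ we obtain a class $v$, a block $\mathcal Z$ of class $v$, and a slope-stable sheaf $S'\notin\mathcal Z$ of class $v$. Thus $\MM(v)$ is disconnected. The rank of $v$ tends to infinity with $l$.

To obtain (b), note that $\chi(v)=-c-k$ and choose $k$ so that $\chi(v)$ is coprime to $\rk v$. A proper subsheaf of a sheaf of class $v$ cannot then have the same reduced Hilbert polynomial, so every semistable sheaf of class $v$ is stable. A universal family exists by \cite[Thm.~4.6.5]{HL10}.

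To obtain (a), apply Proposition \ref{complete}(1) to $\mathcal Z\cup\{S'\}$ and Proposition \ref{complete}(2) to $\mathcal Z$, with the same large twist. This yields a new block of slope-stable sheaves, and a slope-stable sheaf of the same class outside it. The operation lowers the projective dimension of each sheaf by one, unless it is already zero. A torsion-free sheaf on $\PP^n$ has projective dimension at most $n-1$, so after $n-1$ repetitions all the sheaves involved are locally free. By Lemma \ref{component}, the resulting block is a union of connected components of the moduli space, and any one of them is as required. \qed

\subsection{Examples and remarks}

\begin{example}
On $\PP^3$, inequality \eqref{choice} holds for $t=8$, with $a=45$. The sheaves of $\mathcal N$ have rank $45$, $c_1=0$, $c_2=11$ and Hilbert polynomial $45\binom{x+3}{3}-11x-44$. The sheaf $N'$ is the direct sum of $\OO^{\oplus4}$ and the kernel of a map from $\OO^{\oplus41}$ onto a rank one sheaf on a plane curve of degree $10$. The bundles $K$ and $K'$ both have rank $45\binom{m+3}{3}-11m-89$ and degree $45m$, and
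\[
[K]-[K']=[\OO_\ell(-m)]
\]
for a line $\ell$. On the other hand, a quotient line bundle of $K|_\ell$ has degree at least $4-m$.

For $l\gg0$, the block $\mathcal Z$ contains the kernel bundles of the generating subspaces of codimension $l-m+1$ in $H^0(K(l))$. The sheaf $S'$ is obtained from $M_{K'(l)}$ by modifications along a line and at finitely many points. These sheaves are slope-stable and have the same Chern character, but no chain of flat families of semistable sheaves joins $S'$ to a member of $\mathcal Z$.
\end{example}

\begin{remark}
We have not tried to make the bounds on $m$ and $l$ explicit, and the ranks in our examples are very large. The construction gives no information in small rank. It exhibits two connected components, and we do not know whether the number of connected components of the spaces $\MM(v)$ is bounded on a fixed $\PP^n$.
\end{remark}

\begin{thebibliography}{ABJR26}

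\bibitem[ABJR26]{ABJR26}
C. Almeida, N. Bignami, M. Jardim, and A.~T. Ricolfi.
Moduli spaces of rank 2 sheaves on $\PP^3$ via Quot schemes.
arXiv:2611.01961.

\bibitem[AJT22]{AJT22}
C. Almeida, M. Jardim, and A.~S. Tikhomirov.
Irreducible components of the moduli space of rank 2 sheaves of odd determinant on the projective space.
\emph{Adv. Math.}, 402, 2022. arXiv:1903.00292.

\bibitem[Bar77]{Bar77}
W. Barth.
Moduli of vector bundles on the projective plane.
\emph{Invent. Math.}, 42:63--91, 1977.

\bibitem[CH24]{CH24}
I. Coskun and J. Huizenga.
Interpolation and moduli spaces of vector bundles on very general blowups of $\PP^2$.
\emph{\'Epijournal G\'eom. Alg\'ebrique}, 8, Article 7, 2024.

\bibitem[CHK21]{CHK21}
I. Coskun, J. Huizenga, and J. Kopper.
Disconnected moduli spaces of stable bundles on surfaces.
arXiv:2105.04997.

\bibitem[Coa11]{Coa11}
I. Coand\u{a}.
On the stability of syzygy bundles.
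\emph{Internat. J. Math.}, 22:515--534, 2011.

\bibitem[DLP85]{DLP85}
J.-M. Dr\'ezet and J. Le Potier.
Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 18:193--243, 1985.

\bibitem[Ein88]{Ein88}
L. Ein.
Generalized null correlation bundles.
\emph{Nagoya Math. J.}, 111:13--24, 1988.

\bibitem[ELM13]{ELM13}
L. Ein, R. Lazarsfeld, and Y. Mustopa.
Stability of syzygy bundles on an algebraic surface.
\emph{Math. Res. Lett.}, 20:73--80, 2013.

\bibitem[FMR23]{FMR23}
B. Fantechi and R.~M. Mir\'o-Roig.
Moduli of generalized syzygy bundles.
arXiv:2306.04317.

\bibitem[GJ21]{GJ21}
D. Guimar\~aes and M. Jardim.
Moduli spaces of quasi-trivial sheaves.
arXiv:2108.01506.

\bibitem[Gre89]{Gre89}
M. Green.
Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann.
In \emph{Algebraic curves and projective geometry}, Lecture Notes in Math. 1389, pages 76--86. Springer, 1989.

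\bibitem[Har66]{Har66}
R. Hartshorne.
Connectedness of the Hilbert scheme.
\emph{Publ. Math. IH\'ES}, 29:5--48, 1966.

\bibitem[Har78]{Har78}
R. Hartshorne.
Stable vector bundles of rank 2 on $\PP^3$.
\emph{Math. Ann.}, 238:229--280, 1978.

\bibitem[HL10]{HL10}
D. Huybrechts and M. Lehn.
\emph{The geometry of moduli spaces of sheaves}.
Second edition, Cambridge University Press, 2010.

\bibitem[JMT17]{JMT17}
M. Jardim, D. Markushevich, and A.~S. Tikhomirov.
Two infinite series of moduli spaces of rank 2 sheaves on $\PP^3$.
\emph{Ann. Mat. Pura Appl.}, 196, 2017. arXiv:1604.01605.

\bibitem[Mai17]{Mai17}
A. Maiorana.
Moduli of semistable sheaves as quiver moduli.
arXiv:1709.05555.

\bibitem[Mon26]{Mon26}
S. Mondal.
Stability of syzygy bundles of Gieseker stable sheaves on surfaces.
arXiv:2612.40463.

\bibitem[OSS80]{OSS80}
C. Okonek, M. Schneider, and H. Spindler.
\emph{Vector bundles on complex projective spaces}.
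Birkh\"auser, 1980.

\bibitem[Par96]{Par96}
K. Pardue.
Deformation classes of graded modules and maximal Betti numbers.
\emph{Illinois J. Math.}, 40:564--585, 1996.

\bibitem[Rek23]{Rek23}
N. Rekuski.
Stability of kernel sheaves associated to rank one torsion-free sheaves.
arXiv:2303.13459.

\bibitem[Sch21]{Sch21}
B. Schmidt.
Sheaves of low rank in three dimensional projective space.
arXiv:2112.06260.

\bibitem[Vak06]{Vak06}
R. Vakil.
Murphy's law in algebraic geometry: badly-behaved deformation spaces.
\emph{Invent. Math.}, 164:569--590, 2006.

\end{thebibliography}

\end{document}
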